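# Almost all matroids are non-algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that asymptotically almost every matroid has the Vámos matroid as a minor. Hence almost every matroid is algebraic over no field. We also prove that almost every matroid has trivial automorphism group, and that almost every matroid of rank $r$ has girth at least $r-1$. The last statement is within one of the paving conjecture; the best previous lower bound was logarithmic in the number of elements.

## 1. Introduction

A property holds for *almost all* matroids if the proportion of matroids on $[n]=\{1,\dots,n\}$ having it tends to $1$ as $n\to\infty$. The Vámos matroid $V_8$ has rank four. Its ground set consists of four disjoint pairs, and its nonbases are five of the six unions of two of these pairs.

### Previous results

Mayhew, Newman, Welsh and Whittle [6] made three conjectures relevant here: almost all matroids are paving, almost all are asymmetric, and almost all have any fixed sparse paving matroid, in particular $V_8$, as a minor. To my knowledge, the best previous results are the following.

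* **Representability.** Nelson [7] proved that almost all matroids are linear over no field. Matroids algebraic in characteristic zero are linear [4], so this covers characteristic zero. It does not cover algebraic matroids in positive characteristic.
* **Minors.** Pendavingh and van der Pol proved the minor conjecture for uniform matroids and for $P_6,Q_6,R_6$ [10, 11]. Van der Pol [13] proved that almost every matroid has at least one of the whirl $\mathcal W^3$ and $M(K_4)$ as a minor. All these minors are linear.
* **Girth.** Almost all matroids have girth $\Omega(\log n)$ [11].
* **Symmetry.** For almost all matroids, the automorphism group is trivial or generated by one transposition [12].

We use the last two results in our proofs.

### New results

**Theorem A.** *Almost all matroids have both a $V_8$-minor and a $\mathcal W^3$-minor.*

**Corollary B.** *Almost all matroids are algebraic over no field. Almost all matroids also violate Ingleton's inequality, and so are neither multilinear nor representable over a skew field.*

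Indeed, $V_8$ is algebraic over no field [5], and minors of algebraic matroids are algebraic [9, §6.7]. Also $V_8$ violates Ingleton's inequality [4], whose validity passes to minors.

**Theorem C.** *In almost every matroid $M$, every circuit has at least $r(M)-1$ elements, every hyperplane has at most $r(M)+1$ elements, and all but an $o(1)$ fraction of the nonbases are circuit-hyperplanes.*

**Theorem D.** *Almost all matroids have trivial automorphism group.*

The labelled and unlabelled forms of Theorem D are equivalent [6], so all these results also hold for isomorphism classes. In Section 7 we also disprove a conjecture of Nelson and van der Pol [8] on the number of Ingleton matroids. The full paving conjecture and the general minor conjecture are not settled here.

### Method

Flórez [2] proved Lindström's conjecture by discarding the field and keeping one incidence law of algebraic matroids, the uniqueness of harmonic conjugates. He propagates this law so that a small seed determines a large configuration, until a forced incidence contradicts the given matroid.

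Our argument also involves incidence laws, though different ones. Our obstruction is the Ingleton–Main law violated by $V_8$, because a violation can be created by inserting a single circuit-hyperplane. There are $2^{n-o(n)}$ places to insert it, and we show that the insertion destroys at most $0.61n$ bits of information.

The main difficulty is that an insertion may destroy a large connected family of nonbases. We rule out such families by using forced propagation from a seed as a decoding algorithm, with circuit–cocircuit orthogonality as the forcing rule.

The decomposition of the nonbases into components, their local certificates, and the idea of recording a component by chosen members come from [1, 11]. Insertion of a circuit-hyperplane was used for sparse paving matroids in [12].

## 2. Preliminaries

Logarithms have base two, $n$ is sufficiently large, $E=[n]$, and $L=(\log n)^2$.

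The Johnson graph has the $r$-subsets of $E$ as vertices, two being adjacent if they share $r-1$ elements. Write $\Gamma(x)$ and $\Gamma[x]$ for open and closed neighbourhoods. A ball of radius $k$ has at most $n^{2k}$ vertices.

For a family $A$ of $r$-sets, let $i(A)$ be the number of its stable subsets. Colouring each set by the sum of its elements modulo $n$, as in [3], gives

$$i(A)\ge 2^{|A|/n}. \tag{1}$$

Stable sets are the families of nonbases of sparse paving matroids. Thus there are at least $2^{\binom n{\lfloor n/2\rfloor}/n}$ matroids on $E$. The ranks with $\binom nr<2^n/n^2$ contribute at most $(n+1)2^{2^n/n^2}$ matroids, a vanishing proportion. We therefore fix $r$ with

$$N:=\binom nr\ge 2^n/n^2 .$$

Then $r=(\frac12+o(1))n$, so $0.49n\le r\le0.51n$. All estimates are uniform in such $r$. Let $\mathcal M$ be the set of rank-$r$ matroids on $E$. The symbols $\mathbb P$ and $\mathbb E$ refer to a uniformly random $M\in\mathcal M$.

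Let $\mathcal G_g\subseteq\mathcal M$ consist of the matroids all of whose circuits and cocircuits have size at least $g$. Put $g_0=\lceil(\log n)^{3/4}\rceil$ and $\mathcal G=\mathcal G_{g_0}$. By the girth theorem of [11] and duality, almost all matroids have girth and cogirth at least $g_0$. So, for each of our theorems, it suffices to show that the probability that $M$ lies in $\mathcal G$ and fails the conclusion is $o(1)$.

A *row* is the family of $r$-sets containing a given $(r-1)$-set. A *column* is the family of $r$-subsets of a given $(r+1)$-set. A *clique* will always mean a row or a column. Each clique has between $0.49n$ and $n$ members, and distinct cliques share at most two members. Two adjacent sets lie in exactly one row and one column, and these contain all their common neighbours.

A clique is *full* if it consists of nonbases. If $x,y$ are adjacent nonbases, submodularity shows that $x\cap y$ is dependent or $x\cup y$ is nonspanning. Hence **two adjacent nonbases lie in a common full clique.**

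A *component* of $M$ is a connected component of the subgraph induced by the set $\mathcal N(M)$ of nonbases. The singleton components are the circuit-hyperplanes, and we denote their set by $H=H(M)$. Put $U=\mathcal N(M)\setminus H$. The following lemma is essentially in [11].

**Lemma 1.** *Let $\mathcal N_0$ be a union of components of $M$, and let $S$ be stable with $\Gamma[S]\cap\mathcal N_0=\emptyset$. Then $\mathcal N_0\cup S$ is the set of nonbases of a matroid in $\mathcal M$.*

*Proof.* Take the members of $S$ and the circuits of $M$ contained in members of $\mathcal N_0$. Add all $(r+1)$-sets containing none of these, and call the resulting antichain $\mathcal C$. The $r$-sets containing a given circuit form a connected family. So the $r$-sets containing a member of $\mathcal C$ are exactly those in $\mathcal N_0\cup S$, and these are not all the $r$-sets.

We check circuit elimination for distinct $C_1,C_2\in\mathcal C$ and $e\in C_1\cap C_2$. It is automatic if $|C_1\cup C_2|\ge r+2$. Otherwise take an $(r+1)$-set $T\supseteq C_1\cup C_2$, and elements $f_1\in C_2\setminus C_1$ and $f_2\in C_1\setminus C_2$. The sets $T-f_1$ and $T-f_2$ are adjacent members of $\mathcal N_0\cup S$, so both lie in $\mathcal N_0$. Thus $C_1,C_2$ are circuits of $M$. A circuit of $M$ inside $(C_1\cup C_2)-e$ lies in the nonbasis $T-e$, which is adjacent to $T-f_1$. That circuit therefore belongs to $\mathcal C$. ∎

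## 3. Large components

**Proposition 2.**

(a) *For every $u$, the number of pairs $(M,\gamma)$, with $M\in\mathcal G$ and $\gamma$ a component of $M$ of size $u$, is at most $2^{\,n+1-u/(2n)}|\mathcal M|$.*

(b) *The probability that $M\in\mathcal G$ and $M$ has a circuit of size at most $r-2$ or a cocircuit of size at most $n-r-2$ is $o(1)$.*

We will replace $\gamma$ by a stable subset of itself in many ways, so that $\gamma$ can be recovered from the resulting matroid with little extra information. In §§3.1–3.2, fix $g\ge g_0$, a matroid $M\in\mathcal G_g$, and a component $\gamma$ of size $u$.

### 3.1. Certificates

There are two types of *certificate*.

* A circuit $C$ with $|C|\le r$ *covers* the $r$-sets containing it. Its *depth* is $\delta(C)=r-|C|$.
* A cocircuit $D$ with $|D|\le n-r$ covers the $r$-sets disjoint from it. Its depth is $\delta(D)=n-r-|D|$.

The type is part of the data. The sets covered by a certificate lie in one component, and we consider only the certificates of $\gamma$. Dualising $M$ and complementing all $r$-sets interchanges the two types, so every statement below has a dual.

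Call a nonbasis $w$ *regular* if it has rank $r-1$, and *irregular* otherwise. A regular nonbasis is covered by exactly one circuit $C(w)$ and exactly one cocircuit $D(w)$. If $a\in C(w)$ and $b\in D(w)$, then $w-a+b$ is a basis. So these two certificates cover all nonbases adjacent to $w$.

Let $\deg K$ be the number of regular nonbases covered by a certificate $K$. Then

$$\sum_K\deg K\le 2u. \tag{2}$$

Call $K$ *heavy* if $\deg K\ge(\delta(K)+1)nL$.

In a matroid of rank $k\ge1$ and cogirth at least $g$, a flat of rank $j<k$ omits at least $g+k-1-j$ elements. Choosing elements one at a time shows that such a matroid has at least $\binom{g+k-1}{k-1}$ independent sets of size $k-1$.

For a circuit $C$ of depth $\delta\ge1$, the matroid $M/C$ has rank $\delta+1$ and cogirth at least $g$, and $\deg C$ counts its independent $\delta$-sets. Apply the preceding bound to $M/C$, and also to $M/C/e$ for each nonloop $e$. This gives

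$$\deg C\ge\binom{g+\delta}{\delta},\qquad
\deg C\ge\frac{|E\setminus\operatorname{cl}C|}{\delta}\binom{g+\delta-1}{\delta-1}\ge|E\setminus\operatorname{cl}C|. \tag{3}$$

We draw two consequences.

**(H1)** *A certificate of size at most $n/5$ is heavy.* Here $\delta\ge0.29n$, and $\binom{g+\delta}{\delta}\ge\binom{\delta+3}{3}\ge(\delta+1)\delta^2/6$.

**(H2)** *A circuit $C$ with $\delta(C)\ge4$ and $|E\setminus\operatorname{cl}C|\ge n/5$ is heavy.* The quantity $\binom{g+\delta-1}{\delta-1}/(\delta(\delta+1))$ is nondecreasing in $\delta$. So $\deg C/(\delta+1)\ge ng^3/600\ge nL$.

**Lemma 3.** *There is a family $\mathcal A$ of certificates of $\gamma$, containing all heavy ones, such that*

$$\sum_{K\in\mathcal A}(\delta(K)+1)\le\frac{3u}{nL} \tag{4}$$

*and such that the following statement and its dual hold:*

**(A)** *Every irregular $z\in\gamma$ with $|E\setminus\operatorname{cl}z|\ge n/5$ contains a circuit from $\mathcal A$.*

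*Proof.* Include each certificate $K$ independently with probability $\min\{1,\deg K/((\delta(K)+1)nL)\}$. By (2), the expected sum in (4) is at most $2u/(nL)$.

Let $z$ be as in (A), and suppose it contains no heavy circuit. By (H2) and (3), each circuit in $z$ has depth between $1$ and $3$ and degree at least $n/5$. It is therefore included with probability at least $1/(20L)$. For every $a\in z$ the set $z-a$ is dependent, so $z$ contains at least $r/3$ circuits. Hence (A) fails for $z$ with probability at most $e^{-r/(60L)}$.

Repair each failure of (A) or its dual by adding one certificate of depth at most $3$. This adds at most $8ue^{-r/(60L)}\le u/(nL)$ to the expected sum, so some outcome satisfies (4). ∎

Fix such a family $\mathcal A$.

**Lemma 4.** *Suppose $w\in\gamma$ is covered by no member of $\mathcal A$.*

(i) *The nonbasis $w$ is regular, and $C(w)$ and $D(w)$ have depth at most $3$.*

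(ii) *If $\delta(C(w))\ge2$, then for each $a\in w\setminus C(w)$ there is a cocircuit $D\in\mathcal A$ that covers a neighbour of $w$ and satisfies $D\cap w=\{a\}$. The dual statement also holds.*

*Proof.* By (H1), every cocircuit disjoint from $w$ has more than $n/5$ elements. Thus $|E\setminus\operatorname{cl}w|>n/5$. Now (A), (H2) and duality give (i).

For (ii), choose another element $a'\in w\setminus C(w)$ and put $Y=w-a-a'$. The matroid $M/Y$ has rank three. Its nonloops include $D(w)$, so their number $m$ exceeds $n/5$. Let $P$ be a largest parallel class of $M/Y$. Each independent pair of $M/Y$ extends $Y$ to a regular nonbasis containing $C(w)$. Hence

$$m(m-|P|)/2\le\deg C(w)<4nL,$$

and $m-|P|<40L$. In particular there is an element $p\in P\cap D(w)$.

The flat $F=\operatorname{cl}(w-a+p)$ is a hyperplane containing $\operatorname{cl}(Y)\cup P$. It omits $a$, since $w+p$ is spanning. So $D=E\setminus F$ has fewer than $40L$ elements, meets $w$ exactly in $a$, and covers $w-a+p$. By (H1), $D\in\mathcal A$. ∎

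### 3.2. Exploring a component

We define a random exploration of $\gamma$. It maintains a family $\mathcal K$ of *known* certificates, initially consisting of one fixed certificate of $\gamma$, the *seed*. From now on, *covered* without qualification means covered by a known certificate. The word "first" refers to fixed orders that do not depend on $M$.

**Updating.** Before every step, repeat the following as long as possible. Take the first unexamined $r$-set at distance at most two from a covered set, and *examine* it: add to $\mathcal K$ all members of $\mathcal A$ that cover it. Afterwards:

**(U)** *Every member of $\mathcal A$ that covers a set at distance at most two from a covered set is known.*

There are at most $un^4$ examinations in the whole exploration.

**Predictions.** For an uncovered $r$-set $w$, define

$$\widehat C(w)=w\setminus\{a: D\cap w=\{a\}\text{ for some known cocircuit }D\},$$

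$$\widehat D(w)=(E\setminus w)\setminus\{b: C\setminus w=\{b\}\text{ for some known circuit }C\}.$$

Suppose $w\in\gamma$ is uncovered and adjacent to a covered set. By (U), Lemma 4 applies to $w$, and the certificates in its part (ii) are known. A circuit and a cocircuit never meet in exactly one element, so $C(w)\subseteq\widehat C(w)$. Therefore

$$\widehat C(w)=C(w),\quad\text{unless }\delta(C(w))=1\text{ and }\widehat C(w)=w. \tag{5}$$

Dually, $\widehat D(w)=D(w)$ unless $\delta(D(w))=1$ and $\widehat D(w)=E\setminus w$.

**A step.** Take the first pair $(x,K)$, not taken before, such that $K$ is known, $x$ is uncovered, and $x$ is adjacent to a set covered by $K$. Stop if there is no such pair. We describe the step when $K=D$ is a cocircuit; the other case is dual.

We have $|x\cap D|=1$. Put $I=x\setminus D$ and $Q=\{I+e:e\in D\}$. Every member of $Q$ is adjacent to a set covered by $D$. By (5), every uncovered nonbasis $w\in Q$ satisfies $\widehat C(w)=C(w)$.

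*Case 1: another known cocircuit is disjoint from $I$.* Then $I$ lies in two distinct hyperplanes, so it is dependent and $x\in\gamma$. Add $C(x)=\widehat C(x)$ to $\mathcal K$.

*Case 2: Case 1 does not apply, and $I$ is independent.* Then $Q$ consists of bases. Do nothing.

*Case 3: Case 1 does not apply, and $I$ is dependent.* Then $Q\subseteq\gamma$. Since $x$ is regular, $I$ has rank $r-2$. So every member of $Q$ is regular, with the unknown circuit $C(x)$. No known cocircuit covers a member of $Q$ either, so all members of $Q$ are uncovered.

Call $e\in D$ *exceptional* if $\widehat D(I+e)\ne D(I+e)$. If at least half of the elements of $D$ are not exceptional, choose one of those uniformly at random; this is an *ordinary move*. Otherwise choose an exceptional element uniformly at random; this is an *exceptional move*. For the chosen $e$, call $w=I+e$ a *marker*, and add $C(w)$ and $D(w)$ to $\mathcal K$.

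This completes the description of a step. Whenever $x$ is a nonbasis, it is covered after the step. Since $\gamma$ is connected, **the covered sets at termination are exactly the members of $\gamma$.**

**Lemma 5.** *If $e$ is exceptional in Case 3, then $\operatorname{cl}(I+e)=I+e+b$ for some $b\in D$. The total number of exceptional moves is at most $17u/(gn)$.*

*Proof.* By the dual of (5), the hyperplane $T_e=\operatorname{cl}(I+e)$ has the form $I+e+b$ and contains no known circuit. If an $r$-subset of $T_e$ were irregular, then (A) and (U) would give a known circuit in it. So all $r$-subsets of $T_e$ are regular, and each spans $T_e$. In particular $I+b$ spans $e$. It therefore does not lie in the hyperplane $E\setminus D$, which proves $b\in D$.

At most $u/(r+1)$ hyperplanes of size $r+1$ have all their $r$-subsets regular and in $\gamma$, since distinct such hyperplanes share no $r$-subset. In an exceptional move there are at least $|D|/4\ge g/4$ distinct hyperplanes $T_e$. None contains a known circuit before the move, and all contain the known circuit $C(x)$ afterwards. So each hyperplane is counted in at most one move. Including the dual moves, the total is at most

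$$\frac4g\left(\frac u{r+1}+\frac u{n-r+1}\right)\le\frac{17u}{gn}.\qquad∎$$

Let $S_0$ be the set of markers. A marker is uncovered when chosen, and all its nonbasis neighbours are covered immediately afterwards. So $S_0$ is stable. If there were $s$ ordinary and $t$ exceptional moves, Lemma 4(i) gives

$$|\Gamma[S_0]\cap\gamma|\le4n(s+t). \tag{6}$$

Finally, choose a uniformly random stable subset $S_1$ of $\gamma\setminus\Gamma[S_0]$. By Lemma 1, there is a matroid $M'\in\mathcal M$ with

$$\mathcal N(M')=(\mathcal N(M)\setminus\gamma)\cup S_0\cup S_1 .$$

A *run* is a complete sequence of random choices, including $S_1$. For fixed $(M,\gamma)$, distinct runs give distinct $M'$. Indeed, in Case 3 the marker is the only nonbasis of $M'$ in $Q$, so $M'$ determines the choices one after another.

### 3.3. Decoding

We define a random decoder that sees only $M'$. It tries to simulate the exploration, and gives up if an instruction is meaningless.

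1. It guesses the seed, a subset of $E$ with a type, uniformly at random.
2. When examining $x$, it repeatedly either ends the examination, with probability $1-n^{-6}$, or guesses another certificate. To guess one, it picks a uniform type, a uniform $\delta\in\{0,\dots,n-1\}$, and $\delta$ independent uniform elements of $E$. It removes these elements from $x$ or from $E\setminus x$, according to the type.
3. It recognises and performs Case 1 using $\mathcal K$ alone. Otherwise, if $Q$ contains no nonbasis of $M'$, it is in Case 2. If $Q$ contains one, it is in Case 3, and that nonbasis is the marker $w$.
4. In Case 3 it sets $C(w)=\widehat C(w)$ and tosses a fair coin to guess the kind of move. For an ordinary move it sets $D(w)=\widehat D(w)$. For an exceptional move it guesses $b\in D$ uniformly and sets $D(w)=E\setminus(w+b)$. Dual steps are treated dually.

It outputs the family $\gamma$ of covered sets and the matroid with nonbases $\mathcal N(M')\cup\gamma$.

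Fix a run for $(M,\gamma)$, with probability $p$ and result $M'$. Let $q$ be the probability that the decoder, given $M'$, outputs $(M,\gamma)$.

In item 2, each required certificate $K$ is guessed with probability at least $n^{-8(\delta(K)+1)}$. By (4), the guesses in all examinations together contribute a factor of at least

$$(1-n^{-6})^{un^4}\,n^{-24u/(nL)}\ge2^{-25u/(n\log n)}$$

to $q$. Each move contributes a factor of at most $2/|D|$ to $p$. An ordinary move contributes $1/2$ to $q$, and by Lemma 5 an exceptional move contributes $1/(2|D|)$. Thus

$$\frac qp\ \ge\ 2^{-n-1-25u/(n\log n)}\,(g/4)^s\,4^{-t}\;i(\gamma\setminus\Gamma[S_0]). \tag{7}$$

Let $\mathcal P$ be a set of pairs $(M,\gamma)$ such that the right side of (7) is at least $\Lambda$ for every run of every pair. Sum $\Lambda p\le q$ over all pairs and runs. For each pair the values of $p$ sum to $1$, and distinct runs have distinct results. For each $M'$ the probabilities of the decoder's outputs sum to at most $1$. Hence

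$$|\mathcal P|\le|\mathcal M|/\Lambda. \tag{8}$$

*Proof of Proposition 2.* (a) Take $g=g_0$. By (1), (6) and Lemma 5, the right side of (7) is at least

$$2^{-n-1}(g/64)^s\,2^{(u/n)(1-25/\log n-102/g)}\ge2^{-n-1+u/(2n)}.$$

Apply (8).

(b) By (a), the probability that $M\in\mathcal G$ has a component larger than $3n^2$ is $O(n2^{-n/2})$. Suppose $M$ has no such component. A certificate of depth at least three covers $\Omega(n^3)$ sets, so $M$ has none. Thus $M\in\mathcal G_g$ for $g=\lceil0.4n\rceil$.

Use this $g$, fix $u\le3n^2$, and consider the pairs $(M,\gamma)$ with $|\gamma|=u$ in which $\gamma$ has a certificate $K$ of depth two. In any run, $t\le128$ by Lemma 5. We claim that the right side of (7) is at least $n^{\Omega(n)}$. This is immediate if $s\ge n/1000$.

Otherwise (6) gives $|\Gamma[S_0]\cap\gamma|\le n^2/100$. The certificate $K$ covers at least $0.12n^2$ sets, each equal or adjacent to at most $2n$ of them. At least $n^2/10$ of these lie outside $\Gamma[S_0]$. Choosing $j=\lfloor n/40\rfloor$ pairwise nonadjacent ones greedily gives

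$$i(\gamma\setminus\Gamma[S_0])\ge(n^2/20)^j/j!\ge n^j.$$

This proves the claim. Apply (8) and sum over $u\le3n^2$. ∎

Call a component *large* if it has more than $nL$ members, and *small* if it has between $2$ and $nL$ members. Let $U_{\rm large}$ and $U_{\rm small}$ be the corresponding unions. Proposition 2(a) and $2^n\le n^2N$ give

$$\mathbb E\big[\mathbf 1_{\mathcal G}|U_{\rm large}|\big]\le\sum_{u>nL}u\,2^{n+1-u/(2n)}\le Nn^{-30}. \tag{9}$$

## 4. Small components

A *mate* of $w\in H$ is a basis whose only nonbasis neighbour is $w$. Let $W=W(M)$ be the set of all mates of circuit-hyperplanes.

**Lemma 6.** $\mathbb E|W|=O(Nn^{-1/2}\log n)$.

*Proof.* Fix an $r$-set $v$. If $v\in H$, Lemma 1 lets us replace $v$ by any stable set $S$ of its mates. The resulting matroid determines $S$, as its set of nonbases in $\Gamma[v]$, and hence determines $M$. By (1),

$$\mathbb P(v\in H\text{ and }v\text{ has more than }4n\log n\text{ mates})\le n^{-4}. \tag{10}$$

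Let $\pi(M)$ be the number of ordered pairs $(v,z)$ of adjacent members of $W$. Given such a pair, let $w$ be the nonbasis neighbour of $v$, and form $M'$ by replacing the circuit-hyperplane $w$ by $v$. The map $(M,v,z)\mapsto(M',v,w,z)$ is injective. In $M'$, the set $w$ is a mate of $v$, and $z$ is a neighbour of $v$ with at most two nonbasis neighbours.

For fixed $M'$ there are at most $2N$ such pairs $(v,z)$. So at most $8Nn\log n$ triples $(v,w,z)$ arise in which $v$ has at most $4n\log n$ mates. By (10), the other triples number at most $N$ on average. Hence $\mathbb E\,\pi=O(Nn\log n)$.

Every $r$-set lies in $r$ of the $Nr/(n-r+1)$ rows. Cauchy–Schwarz over the rows gives

$$\pi(M)\ge r(n-r+1)|W|^2/N-rN.$$

Thus $\mathbb E|W|^2=O(N^2n^{-1}\log n)$, which implies the lemma. ∎

**Lemma 7.** *A small component has diameter at most $5L$. Over all $M\in\mathcal M$, at most $n^{16L}$ different small components contain a given $r$-set. Moreover,*

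$$\mathbb E|U_{\rm small}|=O(Nn^{-3/2}\log n).$$

*Proof.* Let $\gamma$ be small. An irregular member, or a certificate of depth at least two, would give $|\gamma|=\Omega(n^2)$. So each member of $\gamma$ lies in at most one full row and at most one full column. Hence $\gamma$ is the union of its $k$ full cliques, where $k\le2nL/(0.49n)\le5L$. This bounds the diameter. Starting from a given member, we can list the cliques so that each contains a member already seen. There are at most $n^3$ choices for each clique, which proves the second assertion.

Call a member of $\gamma$ *private* if it lies in only one full clique. Each full clique has at least $0.49n-2k\ge0.4n+1$ private members. Choose one private member of each full clique, forming a set $S$. Choose one more private member $v$ in the first clique. There are at least $(0.4n)^{k+1}\ge0.16\,n|\gamma|$ choices.

Adjacent nonbases lie in a common full clique, so $S$ is stable. Replace $\gamma$ by $S$ to obtain $M'$. Then $v\in W(M')$.

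We claim that $(M',v)$ and one more bit determine $\gamma$, and hence $M$ and $S$. The first clique is the row or the column through $v$ and its nonbasis neighbour, and the bit says which. Suppose a full clique $Q$ of $\gamma$ has been found, and let $z\in Q$. Then $z$ lies in a second full clique exactly when it has a neighbour $y\in\mathcal N(M')\setminus Q$. In that case the second clique is the one through $z$ and $y$ of the type opposite to $Q$. By connectedness, this recovers $\gamma$.

It follows that $0.16\,n\,\mathbb E|U_{\rm small}|\le2\,\mathbb E|W|$. Apply Lemma 6. ∎

Together with (9), this gives

$$\mathbb E\big[\mathbf 1_{\mathcal G}|U|\big]=O(Nn^{-3/2}\log n). \tag{11}$$

## 5. Inserting a circuit-hyperplane

For an $r$-set $X$, let $M_X$ be obtained from $M$ by relaxing all circuit-hyperplanes in $\Gamma[X]$. Put

$$A_X=\{y\in\Gamma[X]:\Gamma[y]\cap\mathcal N(M_X)=\emptyset\}.$$

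The family $A_X$ is determined by $(M_X,X)$, and $H\cap\Gamma[X]$ is a stable subset of it. Call $X$ *cheap* for $M$ if:

* **(C1)** no member of a large component is within distance four of $X$;
* **(C2)** $|\Gamma[X]\cap U|\le n^{3/4}$;
* **(C3)** $X\in H$ or $i(A_X)\le2^{0.6n}$.

Members of $H$ automatically satisfy (C2) and (C3). Call $M$ *typical* if:

* **(T1)** all but at most $Nn^{-10}$ of the $r$-sets satisfy (C1);
* **(T2)** all but at most $Nn^{-1/5}$ of the $r$-sets are cheap;
* **(T3)** $|U|\le Nn^{-5/4}$ and $|H|\ge N/(4n\log n)$.

**Lemma 8.** $\mathbb P(M\in\mathcal G\text{ and }M\text{ is not typical})=o(1)$.

*Proof.* Count failures only on the event $\mathcal G$. By (9), the expected number of sets failing (C1) is at most $Nn^{-22}$. By (11), the expected number failing (C2) is $O(Nn^{-1/4}\log n)$.

For $a\in X$, let $k_a$ count the members of $A_X\setminus\{X\}$ in the row of $X-a$. Put $\xi(X)=\sum_a\max(k_a-1,0)$. Then

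$$i(A_X)\le1+\prod_a(1+k_a)\le1+2^{r+\xi(X)}.$$

So failure of (C3) implies $\xi(X)\ge0.08n$.

Let $y\in A_X\setminus\{X\}$. The nonbases of $M$ in $\Gamma[y]$ are circuit-hyperplanes lying in the row or column through $X$ and $y$. Thus $y$ is of one of four kinds:

1. $y\in H$;
2. $y$ is *free*, meaning that $\Gamma[y]$ contains no nonbasis of $M$;
3. $y\in W$;
4. $y$ has exactly two nonbasis neighbours, both in $H$.

A given $y$ of the third kind occurs for at most $n$ sets $X$, since $X$ is adjacent to $y$ and is equal or adjacent to the nonbasis neighbour of $y$. A given $y$ of the fourth kind occurs for at most four sets $X$, since two sets at distance two have four common neighbours.

If a row contains more than one set of the first two kinds, all those sets are free. The expected number of ordered adjacent pairs $(y,y')$ of free sets is at most $\mathbb E|W|$, because making $y$ a circuit-hyperplane makes $y'$ its mate, and this operation is injective. Each such pair lies in one row, which has at most $n$ members $X$. Consequently

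$$\mathbb E\sum_X\xi(X)\le2n\,\mathbb E|W|+4N.$$

By Lemma 6, the expected number of sets failing (C3) is $O(Nn^{-1/2}\log n)$. Markov's inequality now gives (T1), (T2) and, using (11), the first part of (T3).

Finally, at most $2^{(1/3+o(1))N/n}$ families consist of at most $N/(3n\log n)$ sets of size $r$. By (1), $|\mathcal M|\ge2^{N/n}$. So $|\mathcal N(M)|>N/(3n\log n)$ with probability $1-o(1)$, which gives the second part of (T3). ∎

A *modification of $M$ at $X$* is formed as follows. Choose a family $\mathcal R$ of at most $70$ sets of size $r$ within distance four of $X$. Remove from $\mathcal N(M)$ every component meeting $\Gamma[X]\cup\mathcal R$, and then add $X$. By Lemma 1 the result defines a matroid $M'\in\mathcal M$. If $X$ is cheap, then (C1) and Lemma 7 show that

$$\mathcal N(M)\text{ and }\mathcal N(M')\text{ differ only within distance }6L\text{ of }X. \tag{12}$$

**Lemma 9.** *Let $\mathcal F\subseteq\mathcal M$. Suppose that for each $M\in\mathcal F$ we have chosen modifications at $Nn^{-8}$ or more different cheap sets. Suppose also that, for each $M'$, all the sets $X$ at which $M'$ arises in this way lie in one ball of radius $7L$. Then $|\mathcal F|\le2^{-n/3}|\mathcal M|$.*

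*Proof.* Fix $M'$ and $X$. We count the possible $M$.

By (C1) and (C2), at most $n^{3/4}+70$ non-singleton components were removed, all of them small. By Lemma 7 there are at most $n^{8+16L}$ possibilities for each. At most $70$ circuit-hyperplanes outside $\Gamma[X]$ were removed, with at most $n^8$ possibilities for each. So there are $2^{o(n)}$ possibilities for $M_X$. Given $M_X$, condition (C3) leaves at most $1+2^{0.6n}$ possibilities for $H\cap\Gamma[X]$, and hence for $M$.

Counting the chosen modifications in two ways gives

$$|\mathcal F|\,Nn^{-8}\le|\mathcal M|\,n^{14L}\,2^{0.61n}.$$

Since $N\ge2^n/n^2$, the lemma follows. ∎

## 6. Proofs of the theorems

**Proof of Theorem C.** Combine Proposition 2(b) with Lemma 8 and (T3). ∎

**Proof of Theorem A.** Let $M_0$ be $V_8$ or $\mathcal W^3$, and let $k$ be its rank. A *box* is a family

$$\{S\cup B:B\subseteq Z,\ |B|=k\},$$

where $S,Z\subseteq E$ are disjoint, $|S|=r-k$ and $|Z|=|E(M_0)|$. It has at most $70$ members and diameter at most four. The box *displays* $M_0$ if the sets $B$ for which $S\cup B$ is a basis are the bases of a copy of $M_0$ on $Z$. Every minor can be obtained by contracting an independent set and deleting a coindependent set. So $M$ has an $M_0$-minor exactly when some box displays $M_0$.

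Say that $X$ *completes* $M_0$ if there are a box and a copy of $M_0$ on $Z$ such that $X=S\cup B_0$ for one nonbasis $B_0$ of the copy, and $S\cup B\in H$ for each of its other nonbases $B$. We allow $X\in H$.

**Claim.** *In a typical matroid, at least $Nn^{-8}$ cheap sets complete $M_0$.*

We first deduce the theorem. Let $\mathcal F$ be the set of typical matroids without an $M_0$-minor. For $M\in\mathcal F$ and a cheap set $X$ completing $M_0$, modify $M$ at $X$ using

$$\mathcal R=\{S\cup B:B\text{ is a basis of the copy}\}.$$

Since $M_0$ is sparse paving, the other prescribed circuit-hyperplanes lie outside $\Gamma[X]$ and survive. Thus the box displays $M_0$ in $M'$.

No box displays $M_0$ in $M$. So by (12), the first box displaying $M_0$ in $M'$ contains a set within distance $6L$ of $X$. This places $X$ in a ball of radius $7L$ determined by $M'$. Lemmas 8 and 9 now give the theorem.

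*Proof of the claim for $\mathcal W^3$.* By (T3), an $r$-set has on average $\Omega(n/\log n)$ neighbours in $H$, and it never has more than $n$. So at least $N/n$ sets $Y$ have three neighbours

$$Y-a+a',\qquad Y-b+b',\qquad Y-c+c'$$

in $H$. Since $H$ is stable, the six named elements are distinct. The triples $\{a',b,c\}$, $\{a,b',c\}$, $\{a,b,c'\}$ are the nonbases of a copy of $\mathcal W^3$, so each of these three neighbours completes $\mathcal W^3$. This gives at least $Nn^{-3}$ completing sets in $H$. By (T1), at least $Nn^{-8}$ of them are cheap.

*Proof of the claim for $V_8$.* For pairwise disjoint sets $S,P_1,P_2,P_3,P_4$ with $|S|=r-4$ and $|P_i|=2$, write $X_{ij}=S\cup P_i\cup P_j$. Call the tuple $(S,P_1,P_2,P_3,P_4)$ a *frame* if

$$X_{12},\ X_{13},\ X_{23},\ X_{14}\in H.$$

Its *target* is $X_{24}$. The target completes $V_8$.

We first count frames. For an $(r-2)$-set $R$, let $d(R)$ count the members of $H$ containing it. For an $(r+2)$-set $T$, let $d(T)$ count the members of $H$ inside it. By stability, the pairs $Y\setminus R$ counted by $d(R)$ are pairwise disjoint, as are the pairs $T\setminus Y$ counted by $d(T)$. In particular $d(R),d(T)\le n$.

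There are $(1+o(1))N$ sets of each of the sizes $r\pm2$. By (T3), the mean of $d(R)$ is $\Omega(n/\log n)$. So the number of ordered pairs $(Y,Y')$ in $H$ at distance two is

$$\sum_Rd(R)(d(R)-1)=\Omega(Nn^2/L).$$

Only $O(Nn^2/L^2)$ of them have $d(Y\cap Y')\le n/L$ or $d(Y\cup Y')\le n/L$.

For any other pair, put $R=Y\cap Y'$, $T=Y\cup Y'$, $P_2=Y\setminus R$ and $P_3=Y'\setminus R$. Choose a third member $T\setminus P_1$ of $H$ inside $T$, and a third member $R\cup P_4$ of $H$ containing $R$. The disjointness noted above gives $P_1\subseteq R$ and $P_4\cap T=\emptyset$. With $S=R\setminus P_1$ we obtain a frame, and this frame determines all the choices. Hence there are $\Omega(Nn^4/L^3)$ frames.

Call a frame *lonely* if no other frame has the same $(S,P_1,P_2,P_4)$.

Suppose at least half of the frames are lonely. Given the target $X$, there are at most $n^2$ choices for $P_1$. There are then at most $n$ choices for each of $P_2$ and $P_4$, because $(X\cup P_1)\setminus P_2$ and $(X\cup P_1)\setminus P_4$ lie in $H$. So $X$ is the target of at most $n^4$ lonely frames, and there are $\Omega(N/L^3)$ different targets. By (T2), at least $Nn^{-8}$ of them are cheap.

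Suppose instead that at least half of the frames are not lonely. For such a frame, let $P_3'\ne P_3$ give another frame with the same $(S,P_1,P_2,P_4)$. By stability, $P_3\cap P_3'=\emptyset$. Then $(S,P_1,P_2,P_3,P_3')$ is a frame whose target lies in $H$. Each new frame arises from at most $n^2$ old ones, and each set is the target of at most $n^8$ frames. So there are $\Omega(Nn^{-6}/L^3)$ different targets in $H$. By (T1), at least $Nn^{-8}$ of them are cheap. ∎

**Proof of Theorem D.** By [12], it suffices to rule out transpositions as automorphisms. Fix a transposition $\tau$, and let $\mathcal F$ be the set of typical matroids invariant under $\tau$.

At least $N/3$ sets $X$ satisfy $\tau X\ne X$. For $M\in\mathcal F$, at least $N/4$ of them are cheap. Modify $M$ at each of these, with $\mathcal R=\emptyset$. In $M'$, the set $X$ is a nonbasis and its neighbour $\tau X$ is a basis.

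Let $Y$ be the first $r$-set such that exactly one of $Y,\tau Y$ is a basis of $M'$. Since $M$ is $\tau$-invariant, (12) shows that $X$ is within distance $6L+1$ of $Y$. Lemma 9 gives $|\mathcal F|\le2^{-n/3}|\mathcal M|$. Sum over the $\binom n2$ transpositions and apply Lemma 8. ∎

## 7. There are nevertheless many Ingleton matroids

The logarithm of the number of matroids on $[n]$ is $\Theta\big(\frac1n\binom n{\lfloor n/2\rfloor}\big)$ [1, 3]. Nelson and van der Pol [8] proved that the corresponding logarithm for matroids satisfying Ingleton's inequality is $\Omega\big(\frac{\log n}{n^2}\binom n{\lfloor n/2\rfloor}\big)$, and conjectured that this is the correct order. Their conjecture would have implied the Vámos part of Theorem A, but it is false.

**Proposition 10.** *For large $n$, at least $2^{\binom n{\lfloor n/2\rfloor}/(16n)}$ sparse paving matroids on $[n]$ satisfy Ingleton's inequality.*

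*Proof.* Let $r=\lfloor n/2\rfloor$, and choose a prime $q$ with $2n<q\le4n$. Put $v(x)=(x,x^2)\in\mathbb F_q^2$. We use the classical Sidon property of the parabola: $v(x)+v(y)$ determines the multiset $\{x,y\}$. For $X\subseteq[n]$, let $\sigma(X)=\sum_{x\in X}v(x)$. For $c\in\mathbb F_q^2$, put

$$H_c=\{X:|X|=r,\ \sigma(X)=c+v(s)\text{ for some }s\in\{n+1,\dots,2n\}\}.$$

By averaging, some $c$ satisfies $|H_c|\ge\binom nr n/q^2\ge\binom nr/(16n)$.

The family $H_c$ is stable. Adjacent members $X$ and $X-x+y$ would give $v(y)+v(s)=v(x)+v(s')$, which is impossible since $y\ne x$ and $y\ne s'$.

With $X_{ij}$ as in Section 6, suppose $X_{13},X_{14},X_{23},X_{24}\in H_c$. We have

$$\sigma(X_{13})+\sigma(X_{24})=\sigma(X_{14})+\sigma(X_{23}).$$

By the Sidon property, $\sigma(X_{13})$ equals $\sigma(X_{14})$ or $\sigma(X_{23})$. Then $\sigma(P_3)=\sigma(P_4)$ or $\sigma(P_1)=\sigma(P_2)$, contradicting the same property. Any five edges of $K_4$ contain a four-cycle, so $H_c$ never contains five of the six sets $X_{ij}$.

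By [8, Corollary 3.2], a sparse paving matroid violates Ingleton's inequality only if, for some such tuple, exactly five of the sets $X_{ij}$ are circuit-hyperplanes. So every subset of $H_c$ is the set of nonbases of an Ingleton matroid. ∎

## References

1. N. Bansal, R. Pendavingh, J. van der Pol, *On the number of matroids*, Combinatorica 35 (2015); arXiv:1206.6270.
2. R. Flórez, *Lindström's conjecture on a class of algebraically non-representable matroids*, arXiv:2202.09441.
3. R. L. Graham, N. J. A. Sloane, *Lower bounds for constant weight codes*, IEEE Trans. Inform. Theory 26 (1980), 37–43.
4. A. W. Ingleton, *Representation of matroids*, in Combinatorial Mathematics and its Applications, Academic Press, 1971, 149–167.
5. A. W. Ingleton, R. A. Main, *Non-algebraic matroids exist*, Bull. London Math. Soc. 7 (1975), 144–146.
6. D. Mayhew, M. Newman, D. Welsh, G. Whittle, *On the asymptotic proportion of connected matroids*, European J. Combin. 32 (2011), 882–890.
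7. P. Nelson, *Almost all matroids are non-representable*, Bull. London Math. Soc. 50 (2018); arXiv:1605.04288.
8. P. Nelson, J. van der Pol, *Doubly exponentially many Ingleton matroids*, arXiv:1710.01924.
9. J. Oxley, *Matroid Theory*, second edition, Oxford University Press, 2011.
10. R. Pendavingh, J. van der Pol, *Counting matroids in minor-closed classes*, J. Combin. Theory Ser. B 111 (2015).
11. R. Pendavingh, J. van der Pol, *On the number of bases of almost all matroids*, Combinatorica 38 (2018), 955–985.
12. R. Pendavingh, J. van der Pol, *Asymptotics of symmetry in matroids*, J. Combin. Theory Ser. B 135 (2019); arXiv:1609.04975.
13. J. van der Pol, *Almost every matroid has an $M(K_4)$- or a $\mathcal W^3$-minor*, Electron. J. Combin. 30(4) (2023), P4.23.
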